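\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\alph{enumi})}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Rno}{\R^n\setminus\{0\}}
\newcommand{\Om}{\Omega}
\newcommand{\Omo}{\Omega\setminus\{0\}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title{Isolated singularities and uniqueness of fundamental solutions
for the anisotropic $p$-Laplace equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
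\maketitle

\noindent{\small{\bf Abstract}.
We classify the isolated singularities of nonnegative solutions of
$\sum_{i=1}^n\partial_i(|\partial_iu|^{p_i-2}\partial_iu)=0$
for all exponents $p_i>1$ with harmonic mean $p\le n$.
If $\max p_i<(n-1)p/(n-p)$, then each singular solution differs by a
bounded function from a self-similar fundamental solution, and the Green
function of every bounded open set is unique. For the remaining
exponents all such singularities are removable. In the former range we
also obtain the full classification into removable, weak and strong
singularities when an absorption term $u^s$, $s>0$, is present.
The proofs use neither a Harnack inequality nor a strong comparison
principle.}

\medskip
\noindent{\small\emph{Key words and phrases}:
absorption, anisotropic $p$-Laplacian, B\^ocher's theorem, fundamental
solution, Green function, isolated singularity, removability, uniqueness.}

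\medskip
\noindent{\small Mathematics Subject Classification (2020):
Primary: 35A21; Secondary: 31C45, 35A02, 35A08, 35J70, 35J92.}

\section{Introduction}

The purpose of this paper is to determine how a nonnegative solution of
the anisotropic $p$-Laplace equation
\begin{equation}\label{eq-L}
 Lu:=\sum_{i=1}^n\partial_i(|\partial_iu|^{p_i-2}\partial_iu)=0,
 \qquad 1<p_1\le\dots\le p_n<\infty,\quad n\ge2,
\end{equation}
can behave at an isolated singularity, and to prove that its fundamental
solution is unique.

For the usual $p$-Laplacian with $1<p\le n$ the answer is classical.
Serrin~\cite{Serrin} showed that a positive solution with a nonremovable
singularity at $0$ is comparable to $|x|^{(p-n)/(p-1)}$, or to
$\log(1/|x|)$ if $p=n$. Kichenassamy--V\'eron~\cite{KV} then proved that it
differs from a multiple of this function by a bounded term, and deduced
the uniqueness of Green functions. For $p=2$ this is B\^ocher's theorem.
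The nonlinear proofs rest on the Harnack inequality, on an explicit radial
solution and on the strong comparison principle near that solution.
When the $p_i$ differ, multiples of solutions are not solutions, there is
no radial solution to start from, and the linearized equation is
degenerate or singular as soon as one derivative $\partial_iu$ with
$p_i\ne2$ vanishes.

Define $p$, $q$ and $\beta=(\beta_1,\dots,\beta_n)$ by
\[
 \frac np=\sum_{i=1}^n\frac1{p_i},\qquad q=\frac{(n-1)p}{n-p}
 \qquad\text{and}\qquad \beta_i=\frac1{p_i}-\frac1q .
\]
We always assume that $p\le n$, and let $q=\infty$ if $p=n$. We write
$r^\beta x=(r^{\beta_1}x_1,\dots,r^{\beta_n}x_n)$, and $\Om\subset\R^n$
is an open set containing $0$. A \emph{solution} in an open set is a
locally bounded weak solution with $\partial_iu\in L^{p_i}_{\rm loc}$ for
all $i$. (Local boundedness is not automatic for large $p_n$, see
Giaquinta~\cite{Gia}.) The singularity of a solution in $\Omo$ is
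\emph{removable} if the function is a solution in $\Om$. No growth
condition at $0$ is imposed in any of our results.

\begin{thm}\label{thm-main}
Assume that $p_n<q$. Then \eqref{eq-L} has a continuous solution $\Ga$ in
$\Rno$ such that $-L\Ga=\delta_0$, $\Ga$ is a nonincreasing function of
each\/ $|x_i|$, and for all $r>0$,
\begin{equation}\label{eq-selfsim}
 \Ga(r^\beta x)=\begin{cases}
  r^{-1/q}\Ga(x)>0,&\text{if }p<n,\\
  \Ga(x)+a\log(1/r),&\text{if }p=n,\end{cases}
\end{equation}
where $a>0$ is a constant. Moreover, the following hold with
\[
 \Ga_M(x):=\la\Ga(x/\la),\qquad \la=M^{1/(n-1)}.
\]
\begin{enumerate}
\item Let $u$ be a solution of \eqref{eq-L} in $\Omo$ which is bounded from
below near\/ $0$. Then either the singularity is removable, or there is
$M>0$ such that $-Lu=M\delta_0$ in $\Om$ and $u-\Ga_M$ is bounded near\/ $0$.
\item If $\Om$ is bounded and $M>0$, then exactly one nonnegative solution
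in $\Omo$ has zero boundary values and satisfies $-Lu=M\delta_0$.
\item If $p<n$, then $\Ga_M$ is the only nonnegative solution in $\Rno$
which tends to\/ $0$ at infinity and satisfies $-Lu=M\delta_0$.
\end{enumerate}
\end{thm}

The restriction $p_n<q$ is sharp. Our second result covers all the other
exponents, including the borderline case $p_n=q$. It has no counterpart for
equal exponents.

\begin{thm}\label{thm-rem}
Assume that $p_n\ge q$. If $u$ is a solution of \eqref{eq-L} in $\Omo$ which
is bounded from below near\/ $0$, then its singularity is removable.
\end{thm}

Theorem~\ref{thm-main} also makes it possible to treat the equation
$Lu=u^s$. For the $p$-Laplacian, the corresponding classification is due to
Friedman--V\'eron~\cite{FV} and V\'azquez--V\'eron~\cite{VV}.

\begin{thm}\label{thm-abs}
Assume that $p_n<q$ and $s>0$, and let $u\ge0$ be a solution of $Lu=u^s$ in
$\Omo$. Then exactly one of the following holds.
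\begin{enumerate}
\item The singularity is removable.
\item For some $M>0$, we have $-Lu+u^s=M\delta_0$ and $u/\Ga_M\to1$ as
$x\to0$.
\item $u/W\to1$ as $x\to0$. Here $W$ is a positive continuous solution in
$\Rno$, independent of $u$, such that $W/\Ga\to\infty$ as $x\to0$ and
\[
 W(k^\alpha x)=W(x)/k\quad\text{for }k>0,
 \qquad\text{where }\alpha_i=(s+1)/p_i-1.
\]
\end{enumerate}
Case\/ \textup{(b)} occurs if and only if $s<q-1$, and then for every $M>0$.
Case\/ \textup{(c)} occurs if and only if $p_n-1<s<q-1$.
\end{thm}

Let us describe what was known before. Existence for anisotropic equations
with measure data goes back to Boccardo--Gallou\"et--Marcellini~\cite{BGM}.
Namlyeyeva--Shishkov--Skrypnik~\cite{NSS} obtained pointwise bounds for
source-type solutions, and removability under a growth condition.
C\^\i rstea--V\'etois~\cite{CV} constructed fundamental solutions for
$p_n<q$ (in bounded domains if $p=n$) and proved sharp upper bounds near
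the pole. Thus the existence in Theorem~\ref{thm-main}\,(b) is not new.
Neither is the removability for $s\ge q-1$ in Theorem~\ref{thm-abs}, which is
due to Skrypnik~\cite{Skr}. The exponent $q$ also governs the decay at
infinity for the critical equation, see V\'etois~\cite{Vet}.
To the best of our knowledge, the uniqueness and self-similarity of the
fundamental solution, the asymptotics of general singular solutions and
the case $p_n\ge q$ have remained open. For the parabolic equation in the
fast diffusion range, self-similar solutions were studied by
Feo--V\'azquez--Volzone~\cite{FVV}. As they do, we use Aleksandrov
reflections in the coordinate directions.

For operators which are homogeneous in $u$, uniqueness has been proved
without a strong comparison principle in several settings: for conformal
exponents by Balogh--Holopainen--Tyson~\cite{BHT} and
Bonk--Capogna--Zhou~\cite{BCZ}, for further exponents in metric spaces by
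Bj\"orn--Bj\"orn--Eriksson-Bique--Zhou~\cite{BBEZ}, and on Carnot groups in
the recent preprint~\cite{Carnot}. These works have the Harnack inequality
and two-sided bounds at their disposal. For \eqref{eq-L}, bounded solutions
are locally Lipschitz when $p_1\ge2$, by Bousquet--Brasco~\cite{BB}, but for
general exponents even their continuity is a delicate matter, see the
discussion in Ciani--Galeotti--Skrypnik~\cite{CGS}. We do not use it.

Our argument is a summation over annuli. The flux of the difference of
two equations through the interface between the two solutions is a positive
measure. Its masses on dyadic annuli form a telescoping series, which
converges because of scale-invariant energy bounds. Hence no flux crosses
the interface after a blow-up at the pole. Applying this to a whole
one-parameter family of comparison functions, we show that almost every
limiting interface has zero perimeter, and is therefore empty. This
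replaces the strong comparison principle.

The paper is organized as follows. Section~\ref{sect-prelim} contains
notation and local estimates. In Section~\ref{sect-flux} we introduce the
flux and prove Theorem~\ref{thm-rem}. The bounds on annuli are obtained in
Section~\ref{sect-annuli}, and the blow-up argument is carried out in
Section~\ref{sect-tangent}. Theorems~\ref{thm-main} and~\ref{thm-abs} are
proved in Sections~\ref{sect-green} and~\ref{sect-abs}.

\section{Notation and local estimates}\label{sect-prelim}

Inequalities, suprema and limits of functions are understood up to null
sets. We write $a\lesssim b$ if $a\le Cb$ for an inessential constant $C$.
A \emph{box} is a set $\prod_i(-l_i,l_i)$. Let
$\theta_h(t)=\min\{t_+/h,1\}$ and
\[
 A_i(\xi)=|\xi_i|^{p_i-2}\xi_i,\quad e(\xi)=\sum_{i}|\xi_i|^{p_i},\quad
 D(\xi,\zeta)=(A(\xi)-A(\zeta))\cdot(\xi-\zeta).
\]
Then $D(\xi,\zeta)>0$ for $\xi\ne\zeta$, and for every $\delta>0$,
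\begin{equation}\label{eq-D}
 e(\xi-\zeta)\le\delta e(\xi)+C_\delta D(\xi,\zeta),\qquad
 |\xi-\zeta|\le\delta(1+e(\xi))+C_\delta D(\xi,\zeta).
\end{equation}
The first inequality follows coordinatewise by homogeneity and compactness,
and it implies the second.

For open $G$, let $X(G)$ consist of all $u\in L^\infty_{\rm loc}(G)$ with
$\partial_iu\in L^{p_i}_{\rm loc}(G)$ for all $i$, and $X_c(G)$ of those with
compact support. We say that $u_j\to u$ \emph{in $X(G)$} if the $u_j$ are
locally uniformly bounded, $u_j\to u$ in $L^1_{\rm loc}$ and
$\partial_iu_j\to\partial_iu$ in $L^{p_i}_{\rm loc}$. Here it is enough that
$u_j$ is defined on each compact subset for large $j$. For bounded $G$, let
$X_0(G)$ be the completion of $C_c^\infty(G)$ in the norm
$\sum_i\|\partial_iu\|_{p_i}$.

For $u\in X(G)$ and $f\in L^1_{\rm loc}(G)$, the equation $Lu=f$ means that
\begin{equation}\label{eq-weak}
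 \int(A(\nabla u)\cdot\nabla\ph+f\ph)\,dx=0
\end{equation}
for all $\ph\in C_c^\infty(G)$, and then by mollification for all
$\ph\in X_c(G)$. We treat both our equations at once by writing
\begin{equation}\label{eq-g}
 Lu=g(u),\qquad\text{where } g\equiv0\ \text{ or }\ g(t)=t_+^s .
\end{equation}
Subsolutions satisfy $Lu\ge g(u)$, and supersolutions $Lu\le g(u)$. Adding
a positive constant preserves supersolutions. If $u$ is a subsolution, $v$ is
a supersolution and $(u-v)_+$ is an admissible test function, then testing
with it gives $u\le v$. We refer to this as \emph{comparison}.

If $Lu=f$ and $0\le\psi\le1$ is Lipschitz with compact support, then the test
function $\psi^{p_n}u$ gives the Caccioppoli inequality
\begin{equation}\label{eq-cacc}
 \int\psi^{p_n}e(\nabla u)\,dx\lesssim\int(e(u\nabla\psi)+\psi^{p_n}|fu|)\,dx.
\end{equation}
If $Lw\ge0$, it holds in the same way for $u=(w-k)_+$, without the last term.

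\begin{lem}\label{lem-cpt}
Let $Lu_j=f_j$ in $G$, where the $u_j$ are locally uniformly bounded and the
$f_j$ are locally equiintegrable. Then a subsequence of $u_j$ converges in
$X(G)$.
\end{lem}

\begin{proof}
By \eqref{eq-cacc} and Rellich's theorem, we may assume that $u_j\to u$ a.e.\
and $\partial_iu_j\to\partial_iu$ weakly in $L^{p_i}_{\rm loc}$. For
$0\le\psi\in C_c^\infty(G)$, testing with $\psi(u_j-u)$ shows that
$\int\psi D(\nabla u,\nabla u_j)\,dx$ equals
\[
 -\int(u_j-u)(A(\nabla u_j)\cdot\nabla\psi+f_j\psi)\,dx
 -\int\psi A(\nabla u)\cdot\nabla(u_j-u)\,dx,
\]
which tends to $0$. Now use \eqref{eq-D}.
\end{proof}

The next lemma is a version of the standard local bound, cf.\
Fusco--Sbordone~\cite{FS}. We include the proof, since it is important that
the exponent $p_n-1$ is less than $q-1$.

\begin{lem}\label{lem-sup}
Assume that $p_n<q$.
\begin{enumerate}
\item If $Lw\ge0$ in $B(z,2R)$ and $\int_{B(z,2R)}w_+^{p_n-1}\,dx\le\Lambda$,
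then $w\le C(R,\Lambda)$ in $B(z,R)$.
\item If $Lw_j\ge0$ in $G$ and $\int_G(w_j)_+^{p_n-1}\,dx\to0$, then
$(w_j)_+\to0$ locally uniformly in $G$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $m=p_n$. Troisi's inequality~\cite{Tro} says that
\[
 \|\ph\|_\nu\lesssim\prod_i\|\partial_i\ph\|_{p_i}^{1/n}
 \le\biggl(\int e(\nabla\ph)\,dx\biggr)^{1/p}
 \quad\text{for }\ph\in X_c(B(z,2R)),
\]
with $\nu=np/(n-p)$ if $p<n$. If $p=n$, it follows for every $\nu<\infty$ by
slightly decreasing the exponents. We have
$\vartheta:=(\nu/p-1)/(\nu-m)\in(0,1)$, because $\nu/p-1=\nu-q$ if $p<n$,
and by choosing $\nu$ large if $p=n$.

Let $R\le a<b\le\frac32R$, $k\ge1$, $k_j=(1-2^{-j})k$,
$B_j=B(z,a+2^{-j}(b-a))$ and $Y_j=\int_{B_j}(w-k_j)_+^m\,dx$. Put
$\ph_j=\psi_j^m(w-\frac12(k_j+k_{j+1}))_+$, where $\psi_j$ is a standard
cutoff between $B_{j+1}$ and $B_j$. Since $w-k_j\ge2^{-j-2}$ where
$\ph_j\ne0$, \eqref{eq-cacc} gives
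$\int e(\nabla\ph_j)\,dx\le C^{j+1}(b-a)^{-m}Y_j$. Hence
\[
 Y_{j+1}\le(2^{-j-2}k)^{m-\nu}\int\ph_j^\nu\,dx
 \le C^{j+1}k^{m-\nu}(b-a)^{-m\nu/p}Y_j^{\nu/p}.
\]
Thus $Y_j\to0$ if $k\ge C(b-a)^{-N}Y_0^\vartheta$, for suitable $C$ and $N$.
It follows that
\[
 \sup_{B(z,a)}w_+\le1+C(b-a)^{-N}\Bigl(\Lambda\sup_{B(z,b)}w_+\Bigr)^\vartheta
 \le\frac12\sup_{B(z,b)}w_++\frac{C(R,\Lambda)}{(b-a)^{N/(1-\vartheta)}} .
\]
The usual iteration over the radii \cite[Lemma~6.1]{Giu} concludes the proof.

(b) For fixed large $\la$, apply (a) with $R=\Lambda=1$ to the subsolutions
$\la w_j(x/\la)$. On a given compact set this yields $w_j\le C(1,1)/\la$ for
large $j$.
\end{proof}

\begin{lem}\label{lem-tail}
Assume that $p_n<q$, and fix a box $Q$, $M>0$ and\/ $0<\sigma<q-1$. Then there
are $\eps,C>0$ with the following property. If $v\ge0$ is finite a.e.,
$\min\{v,k\}\in W^{1,1}(Q)$ for all $k$, $|\{v>0\}|\le\eps$ and
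\[
 \int_{\{a<v<b\}}e(\nabla v)\,dx\le M(b-a)\quad\text{for\/ }0\le a<b,
\]
then $\int_Qv^\sigma\,dx\le C$.
\end{lem}

\begin{proof}
Let $m(t)=|\{v>t\}|$ and $\max\{\sigma,p_n-1\}<\tau<q-1$. Suppose that
$m(t)\le h^{-\tau}$ for some $t\ge0$ and $h\ge1$, and let $\ph=\theta_h(v-t)$.
By H\"older's inequality, and since $\tau+1\ge p_i$,
\[
 \|\partial_i\ph\|_1+\|\ph\|_1\le(Mh^{1-p_i})^{1/p_i}m(t)^{1-1/p_i}+m(t)
 \lesssim h^{-(\tau+1)(1-1/p_i)}.
\]
Gagliardo's inequality on $Q$,
$\|\ph\|_{n/(n-1)}^n\lesssim\prod_i(\|\partial_i\ph\|_1+\|\ph\|_1)$, and the
identity $n-n/p=(n-1)(1-1/q)$ now give $m(t+h)\lesssim h^{-(\tau+1)(1-1/q)}$.
As $(\tau+1)(1-1/q)>\tau$, we get $m(t+h)\le(2h)^{-\tau}$ whenever $h\ge h_0$,
for some $h_0\ge1$. With $\eps=h_0^{-\tau}$, induction shows that
$m((2^j-1)h_0)\le(2^jh_0)^{-\tau}$ for all $j\ge0$, and the claim follows.
\end{proof}

\section{The flux and removable singularities}\label{sect-flux}

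By a \emph{cutoff} in $\Om$ we from now on mean a Lipschitz function
$0\le\eta\le1$ with compact support in $\Om$, such that $\eta=1$ near $0$.

\begin{deff}
Let $Lu=f$ in $\Omo$, where $f$ is nonnegative or integrable near $0$.
The \emph{flux} of $u$ is
\[
 M(u)=\int(A(\nabla u)\cdot\nabla\eta+f\eta)\,dx\in(-\infty,\infty].
\]
By \eqref{eq-weak}, it does not depend on the cutoff $\eta$.
\end{deff}

We write $y\prec x$ if $|y_i|<|x_i|$ for all $i$. Note that the following
lemma does not require $p_n<q$.

\begin{lem}\label{lem-flux}
Let $Q$ be a box and let $u\ge0$ be a solution of \eqref{eq-g} in
$Q\setminus\{0\}$, such that $u\le K$ outside a compact subset of $Q$.
\begin{enumerate}
\item For $k>0$, $\min\{u,k\}$ belongs to $X(Q)$ and is a supersolution
in~$Q$. Every $\ph\in X_c(Q)$ vanishing on\/ $\{u>k\}$ is an admissible test
function for~$u$.
\item If $K\le a<b$, then $\int_{\{a<u<b\}}e(\nabla u)\,dx\le M(u)(b-a)$,
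with equality if $g\equiv0$.
\item $M(u)\ge0$, with equality if and only if the singularity is removable.
\item $u(x)\le u(y)+nK$ for a.e.\ $(x,y)\in Q\times Q$ with $y\prec x$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) We use the logarithmic capacity estimate for annuli, cf.\
Bj\"orn--Bj\"orn--Lehrb\"ack~\cite[Proposition~8.1]{BBL}, with the gauge
$N(x)=\max_i|x_i|^{p_i}$. For $r<\frac13$, let
$\zeta_r=\theta_{\log(1/r)}(\log(N/r^2))$. Then
$e(\nabla\zeta_r)\lesssim N^{-1}(\log(1/r))^{-p_1}$ in $\{r^2<N<r\}$. Since
$|\{N<t\}|=2^nt^{n/p}\le2^nt$ for $t\le1$, summing over dyadic values of $N$
gives
\[
 \int e(\nabla\zeta_r)\,dx\lesssim(\log(1/r))^{1-p_1}\to0,
 \quad\text{as }r\to0.
\]
Testing with $(\eta\zeta_r)^{p_n}(k-u)_+$, where $\eta$ is a cutoff, bounds
$\int_{\{u<k\}}(\eta\zeta_r)^{p_n}e(\nabla u)\,dx$ independently of $r$.
Hence $\min\{u,k\}=\lim_{r\to0}\zeta_r\min\{u,k\}\in X(Q)$. For $\ph$ as in the
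statement, we can thus test with $\ph\zeta_r$ and let $r\to0$. Taking
$\ph=\psi\theta_h(k-u)$ with $0\le\psi\in C_c^\infty(Q)$, dropping the term
containing $\theta_h'$ and letting $h\to0$, we see that $\min\{u,k\}$ is a
supersolution.

(b) Test with $\eta(1-\theta_{b-a}(u-a))$, where $\eta$ is a cutoff with
$\eta=1$ on $\{u>K\}$.

(c) By (b), $M(u)\ge0$, and $M(u)=0$ implies that $u\le K$. The singularity is
then removable by (a). The converse is clear.

(d) Let $0<t<l_i$, let $x^t$ be the reflection of $x$ in $\{x_i=t\}$, and let
$k$ be an upper bound for $u$ in $\Sigma=Q\cap\{x_i>t\}$. By (a),
$z(x)=\min\{u(x^t),k\}+K$ is a supersolution in the reflected box $Q^t$.
Since $u\le z$ on $\{x_i=t\}$ in the sense of traces, and near $\partial Q$,
we have $(u-z)_+\one_\Sigma\in X_c((Q\cap Q^t)\setminus\{0\})$. Testing with this
function gives $u(x)\le u(x^t)+K$ for a.e.\ $x\in\Sigma$. Negative $t$ are
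treated in the same way. As $t$ varies between $0$ and $x_i$, the $i$th
coordinate of $x^t$ runs through $(-|x_i|,|x_i|)$. The claim follows from
Fubini's theorem by changing one coordinate at a time.
\end{proof}

When $p_n\ge q$, the superlevel sets are too small to carry any flux, as we
now show.

\begin{proof}[Proof of Theorem~\ref{thm-rem}]
After adding a constant we can apply Lemma~\ref{lem-flux} in a small box $Q$.
Let $M=M(u)<\infty$, $w=(u-K)_+\one_Q$ and $m(t)=|\{w>t\}|$. By local
boundedness, $\{w>t\}\subset B(0,\ell(t))$ with $\ell(t)\to0$ as $t\to\infty$.
The one-dimensional Poincar\'e inequality in the variable $x_n$, applied to
$\theta_t(w-t)$, and Lemma~\ref{lem-flux}\,(b) give
\[
 m(2t)\lesssim\ell(t)^{p_n}Mt^{1-p_n}=o(t^{1-q}).
\]
Let $I=\{i:p_i<q\}$, which contains $1$ since $p_1\le p<q$. For $i\in I$,
\begin{equation}\label{eq-tailflux}
 \int_{\{w>t\}}|\partial_iw|^{p_i-1}\,dx
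 \le\sum_{j=0}^\infty(M2^jt)^{1-1/p_i}m(2^jt)^{1/p_i}=o(t^{1-q/p_i}).
\end{equation}
For $k>1$, put $d_i=k^{1-q/p_i}$ and
$\ph_k=\prod_{i\in I}\theta_1(2-|x_i|/d_i)$. As $d_i\ge1$ for $i\notin I$, the
set $E_k=Q\cap\{\ph_k>0\}$ satisfies $|E_k|\lesssim\prod_{i=1}^nd_i=k^{1-q}$.
Choose $T>1$ so that $\ph_k=1$ on $\{w>T\}$, and test with
$\ph_k(\theta_1(w)-\theta_T(w-T))$. By the equality in
Lemma~\ref{lem-flux}\,(b),
\[
 M\le\int_{E_k\cap\{w<1\}}e(\nabla w)\,dx
 +\sum_{i\in I}\frac1{d_i}\int_{E_k}|\partial_iw|^{p_i-1}\,dx .
\]
The first term tends to $0$ as $k\to\infty$. For fixed $\eps>0$, so does the
contribution to the sum from $\{w>\eps k\}$, by \eqref{eq-tailflux}. The rest
of the $i$th term is at most
\[
 d_i^{-1}(M\eps k)^{1-1/p_i}|E_k|^{1/p_i}\lesssim\eps^{1-1/p_i}.
\]
Hence $M=0$, and Lemma~\ref{lem-flux}\,(c) applies.
\end{proof}

\section{Estimates on annuli and existence}\label{sect-annuli}

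\emph{In the rest of the paper we assume that $p_n<q$, i.e.\ that all
$\beta_i>0$.}

\medskip

Let $\ga=1/q\in[0,1)$, $\rho(x)=\max_i|x_i|^{1/\beta_i}$, $Q_r=\{\rho<r\}$ and
$\eta_r=\theta_1(2-\rho/r)$. We shall use the two commuting scalings
\[
 S_ru(x)=r^\ga u(r^\beta x)\quad\text{and}\quad H_\la u(x)=\la u(x/\la).
\]
The map $x\mapsto r^\beta x$ has Jacobian $r^{1-\ga}$, and with
$\ph^r(x)=\ph(r^\beta x)$ we have
\begin{equation}\label{eq-scale}
\begin{split}
 e(\nabla S_ru)(x)&=r\,e(\nabla u)(r^\beta x),\\
 (A(\nabla S_ru)\cdot\nabla\ph^r)(x)
   &=r^{1-\ga}(A(\nabla u)\cdot\nabla\ph)(r^\beta x),\\
 LS_ru(x)&=r^{1-\ga}Lu(r^\beta x).
\end{split}
\end{equation}
Both scalings preserve \eqref{eq-L}, and
\begin{equation}\label{eq-M}
 M(S_ru)=M(u),\qquad M(H_\la u)=\la^{n-1}M(u).
\end{equation}

\begin{deff}
Let $\cS$ be the class of nonnegative solutions $u$ of \eqref{eq-g} (for
either choice of $g$) in punctured neighbourhoods of $0$, with
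$0<M(u)<\infty$. A function $u\in X(\Omo)$ is \emph{moderate} if $Lu$, taken
in $\Omo$, is integrable near $0$ and
\begin{equation}\label{eq-osc}
 \osc_{Q_{4r}\setminus Q_r}u\lesssim r^{-\ga}\quad\text{for small }r.
\end{equation}
\end{deff}

The class of moderate functions is preserved by $S_r$, $H_\la$ and the addition
of constants. If $u$ is moderate, then \eqref{eq-cacc}, applied to $S_ru$
minus a constant, and \eqref{eq-scale} show that for small $r$,
\begin{equation}\label{eq-annulus}
 \int_{Q_2\setminus Q_1}e(\nabla S_ru)\,dx\lesssim1
 \quad\text{and}\quad\int|A(\nabla u)\cdot\nabla\eta_r|\,dx\lesssim1.
\end{equation}
The following result is our substitute for Serrin's estimate.

\begin{prop}\label{prop-osc}
Every $u\in\cS$ is moderate and satisfies $-Lu+g(u)=M(u)\delta_0$ in the sense
of distributions. If $p<n$, then $u\lesssim\rho^{-\ga}$ near\/ $0$.
\end{prop}

\begin{proof}
As $M(u)<\infty$, $g(u)$ is integrable near $0$. Choose $Q$ and $K$ as in
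Lemma~\ref{lem-flux}, and consider $v=S_ru$ on $Q_2$, where $r<1$ and
$Q_{2r}\Subset Q$. By \eqref{eq-scale}, the inequality in
Lemma~\ref{lem-flux}\,(b) holds for $v$ at all levels above $K$. Let $\eps$ be
given by Lemma~\ref{lem-tail} with $\sigma=p_n-1$, and let $t\ge K$ be minimal
with $|Q_2\cap\{v>t\}|\le\eps$. Fix $c<1$ so small that, outside a set of
measure $\frac12\eps$, every $x\in Q_2$ satisfies $y\prec x$ for all $y\in Q_c$.

Lemmas~\ref{lem-tail} and~\ref{lem-sup}\,(a) give $v\le t+C$ in
$Q_c\setminus Q_{c/4}$, with $C$ independent of $r$. If $t>K$, then
$|Q_2\cap\{v\ge t\}|\ge\eps$, and so $v\ge t-nK$ in $Q_c$ by
Lemma~\ref{lem-flux}\,(d). If $t=K$, this lower bound is trivial. We have
proved \eqref{eq-osc}. When $\ga>0$, summing it over dyadic radii yields
$u\lesssim\rho^{-\ga}$.

By \eqref{eq-annulus},
$\int_{Q_{2r}\setminus Q_r}|A_i(\nabla u)|\,dx\lesssim r^{\beta_i}$, so
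$A(\nabla u)$ is integrable near $0$. For $\ph\in C_c^\infty$, the integral
$\int(A(\nabla u)\cdot\nabla\ph+g(u)\ph)\,dx$ does not change if $\ph$ is
replaced by $\ph\eta_r$. Letting $r\to0$ and using \eqref{eq-annulus} shows that
it equals $M(u)\ph(0)$.
\end{proof}

We call $U$ \emph{monotone} if $U(x)\le U(y)$ for a.e.\ pair with $y\prec x$.
A monotone $U\in L^\infty_{\rm loc}(\Rno)$ will always be identified with
$y\mapsto\esssup_{x\succ y}U(x)$, which equals $U$ a.e.\ by Fubini's theorem
and Lebesgue's differentiation theorem. This representative is lower
semicontinuous and finite, and it is a nonincreasing function of each $|x_i|$.
If $U$ also satisfies one of the identities in \eqref{eq-selfsim}, then it is
continuous. Indeed, for $r<1$ we have $U(y)\le U(r^\beta x)$ for all $y$ near
$x$, and $U(r^\beta x)\to U(x)$ as $r\to1$.

We say that $u\in X(\Omo)$ has \emph{zero boundary values} if
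$(1-\eta)u\in X_0(\Om)$ for all cutoffs $\eta$. For $g\equiv0$, the existence
below is contained in~\cite{CV}, but we need the additional properties.

\begin{prop}\label{prop-exist}
Let $\Om$ be bounded and\/ $0<M<\infty$, and assume that $g\equiv0$ or $s<q-1$.
Then \eqref{eq-g} has a solution $v\ge0$ in $\Omo$ with zero boundary values
and $M(v)=M$. It can be chosen so that the following hold.
\begin{enumerate}
\item If $\Om$ is a box, then $v\to0$ uniformly at $\partial\Om$, and $v$ is
monotone.
\item If $u\ge0$ is a given solution in $\Om'\setminus\{0\}$, where
$\Om\Subset\Om'$, and $M(u)=\infty$, then $v\le u$.
\end{enumerate}
\end{prop}

\begin{proof}
We first choose nonnegative measures $\mu_j\in X_0(\Om)^*$ of mass $M$, with
supports shrinking to $0$, and bounded functions $z_j\ge0$ of finite energy
such that $-Lz_j+g(z_j)\ge\mu_j$. In general, we take smooth $\mu_j$ and
$z_j=C_j(C-|x_1|^{p_1/(p_1-1)})$. In the situation of (b) we take
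$z_j=\min\{u,j\}$. By Lemma~\ref{lem-flux}\,(a), $-Lz_j+g(z_j)$ is then a
nonnegative measure in $X_0(\Om)^*$. Its support shrinks to $0$, and its mass
$\int(A(\nabla u)\cdot\nabla\eta+g(z_j)\eta)\,dx$ tends to $\infty$. For large
$j$, we let $\mu_j$ be its multiple of mass $M$.

By minimizing a convex functional we find $v_j\in X_0(\Om)$ with
\[
 -Lv_j+g(\min\{v_j,\sup z_j\})=\mu_j .
\]
Comparison gives $0\le v_j\le z_j$, so the truncation is inactive. Testing with
$\theta_{b-a}(v_j-a)$ shows that $\int_{\{a<v_j<b\}}e(\nabla v_j)\,dx\le M(b-a)$
for $0\le a<b$. In particular, $|\{v_j>t\}|\lesssim t^{1-p_1}$ by the
Poincar\'e inequality. Apply Lemma~\ref{lem-tail} to the zero extension of
$(v_j-t)_+$, for a fixed large $t$, in a box containing $\Om$. It shows that
$\int_\Om v_j^\sigma\,dx$ is bounded for each $\sigma<q-1$. Hence the $g(v_j)$
are equiintegrable. By Lemma~\ref{lem-sup}\,(a) and comparison with constants,
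the $v_j$ are eventually uniformly bounded outside each neighbourhood of $0$.

By Lemma~\ref{lem-cpt}, a subsequence converges in $X(\Omo)$ to a solution $v$.
Testing with a cutoff $\eta$ and passing to the limit gives $M(v)=M$. As
$(1-\eta)v_j$ is bounded in $X_0(\Om)$, $v$ has zero boundary values. In (b) we
have $v_j\le z_j\le u$. In (a), comparison with affine functions gives
$v_j\lesssim l_i-|x_i|$ for $|x_i|>\frac12l_i$. Thus
Lemma~\ref{lem-flux}\,(d) applies to $v$ with every $K>0$.
\end{proof}

\section{Uniqueness of tangents}\label{sect-tangent}

Let $u\in\cS$. Put $c_r=0$ if $p<n$, and let $c_r$ be the mean value of $S_ru$
over $Q_2\setminus Q_1$ if $p=n$. By Proposition~\ref{prop-osc} and
\eqref{eq-scale}, $S_ru-c_r$ is locally uniformly bounded in $\Rno$ and
$LS_ru\to0$ in $L^1_{\rm loc}(\Rno)$, as $r\to0$. By Lemma~\ref{lem-cpt}, every
sequence $r_j\to0$ therefore has a subsequence along which $S_ru-c_r$ converges
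in $X(\Rno)$. We call the limit $U$ a \emph{tangent} of $u$. It solves
\eqref{eq-L} in $\Rno$, and $M(U)=M(u)$.

\begin{prop}\label{prop-tangent}
There is a continuous monotone solution $\Ga$ of \eqref{eq-L} in $\Rno$,
satisfying \eqref{eq-selfsim} and $M(\Ga)=1$, with the following property.
If $u\in\cS$ and $M=M(u)$, then
\[
 S_ru-c_r\to\Ga_M-c\quad\text{in }X(\Rno),\text{ as }r\to0,
\]
where $c$ is a constant, and $c=0$ if $p<n$.
\end{prop}

The proof is based on two lemmas. Let $u,v\in X(G)$ with
$Lu,Lv\in L^1_{\rm loc}(G)$, put $F=A(\nabla u)-A(\nabla v)$, and let $\psi$ be
Lipschitz with compact support in $G$. Testing with $\psi\theta_h(u-v)$ shows
that
\begin{equation}\label{eq-J}
\begin{split}
 J(u,v;\psi)&:=\lim_{h\to0}\frac1h\int_{\{0<u-v<h\}}\psi D(\nabla u,\nabla v)\,dx\\
 &\phantom{:}=-\int_{\{u>v\}}(F\cdot\nabla\psi+(Lu-Lv)\psi)\,dx .
\end{split}
\end{equation}
This is a positive linear functional of $\psi$. It measures the flux of $F$
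through the boundary of $\{u>v\}$.

\begin{lem}\label{lem-J}
Let $u$ and $v$ be moderate. Assume that $S_{r_j}u-b_j\to U$ and
$S_{r_j}v-b_j\to V$ in $X(\Rno)$, where $r_j\to0$ and $b_j\in\R$. Then
$J(U,V;\,\cdot\,)=0$ in $\Rno$.
\end{lem}

\begin{proof}
Fix a small $r_0$. For $r<r_0$, the quantity $J(u,v;\eta_{r_0}-\eta_r)$ increases
as $r$ decreases. It is bounded, by \eqref{eq-annulus} and the second line of
\eqref{eq-J}, and so it has a finite limit as $r\to0$. Hence, by
\eqref{eq-scale}, for every $R>1$,
\[
 J(S_ru,S_rv;\eta_R-\eta_{1/R})=J(u,v;\eta_{Rr}-\eta_{r/R})\to0,
 \quad\text{as }r\to0.
\]
We can pass to the limit along $r_j$ in the second line of \eqref{eq-J}.
Indeed, the vector fields converge in $L^1_{\rm loc}$, their limit vanishes
a.e.\ on $\{U=V\}$, and the characteristic functions converge locally in
measure on $\{U\ne V\}$. Thus $J(U,V;\eta_R-\eta_{1/R})=0$ for all $R>1$, and the
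claim follows by positivity.
\end{proof}

For a single pair of solutions we cannot deduce from $J=0$ that they are
ordered. This becomes possible after averaging over a family.

\begin{lem}\label{lem-sweep}
Let $I$ be an open interval, and let $U$ and $V_t$, $t\in I$, be solutions of
\eqref{eq-L} in $\Rno$, with $(t,x)\mapsto V_t(x)$ Borel measurable. Assume that
$J(U,V_t;\,\cdot\,)=0$ for all $t$. Assume also that for every interval
$I'\Subset I$ and every ball $B\Subset\Rno$ there is $c>0$ such that
\begin{equation}\label{eq-nondeg}
 V_{t'}(x)-V_t(x)\ge c(t'-t)\quad\text{for }x\in B\text{ and }t<t'\text{ in }I'.
\end{equation}
Then for a.e.\ $t\in I$, either $U>V_t$ a.e.\ or $U\le V_t$ a.e.
\end{lem}

\begin{proof}
Fix $I'$ and $B$, and let
\[
 G_h(t)=\frac1h\int_{B\cap\{0<U-V_t<h\}}(1+e(\nabla U))\,dx .
\]
For each $x\in B$, the set $\{t\in I':0<U(x)-V_t(x)<h\}$ has length at most
$h/c$. Thus $\int_{I'}G_h\,dt$ is bounded independently of $h$, and Fatou's
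lemma shows that $G(t):=\liminf_{j\to\infty}G_{1/j}(t)<\infty$ for a.e.\
$t\in I'$. For such $t$ and any $\delta>0$, \eqref{eq-D} gives
\[
 \int_B|\nabla\theta_h(U-V_t)|\,dx\le\delta G_h(t)
 +\frac{C_\delta}h\int_{B\cap\{0<U-V_t<h\}}D(\nabla U,\nabla V_t)\,dx .
\]
The last term tends to $0$ with $h$, since $J(U,V_t;\,\cdot\,)=0$. By lower
semicontinuity, the total variation of $\one_{\{U>V_t\}}$ in $B$ is at most
$\delta G(t)$, and hence zero. So this function is a.e.\ constant in $B$. The
lemma follows, as $\Rno$ is connected and covered by countably many such
balls.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-tangent}]
Let $v_0$ be the solution given by Proposition~\ref{prop-exist} in a box, with
$g\equiv0$ and $M=1$, and let $\Ga$ be one of its tangents. Then $\Ga$ is
monotone and $M(\Ga)=1$. It suffices to prove \eqref{eq-selfsim}, which implies
continuity, and to identify all tangents of a given $u\in\cS$.

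\emph{Case $p<n$.} Let $V$ be a tangent of some $v\in\cS$. Then
$0\le V\lesssim\rho^{-\ga}$, and $V$ is monotone by Lemma~\ref{lem-flux}\,(d),
since $r^\ga K\to0$. We claim that $V$ is bounded away from $0$ on bounded sets.
All $S_RV$, $R>0$, satisfy the same upper bound as $V$. So by \eqref{eq-cacc}
and H\"older's inequality,
\[
 0<M(v)=\int A(\nabla S_RV)\cdot\nabla\eta_1\,dx
 \lesssim|Q_2\cap\{S_RV>0\}|^{1/p_n},
\]
uniformly in $R$. Hence $V(R^\beta x)>0$ for some $x$ with all $|x_i|\ge c_0$,
where $c_0>0$ is independent of $R$. The claim follows from monotonicity by
letting $R\to\infty$.

For $\la<\la'$ we have $H_{\la'}V(x)-H_\la V(x)\ge(\la'-\la)V(x/\la)$, so the
family $H_\la V$, $\la>0$, satisfies \eqref{eq-nondeg}. Let $U$ be a tangent of
$u\in\cS$ along the same sequence as $V$. Lemma~\ref{lem-J}, applied to $u$ and
$H_\la v$, and Lemma~\ref{lem-sweep} show that for a.e.\ $\la$, either
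$U>H_\la V$ a.e.\ or $U\le H_\la V$ a.e. Now $0<U<\infty$, while $H_\la V$ tends
to $0$ as $\la\to0$ and to $\infty$ as $\la\to\infty$. Since $\la\mapsto H_\la V$
is increasing and continuous in $L^1_{\rm loc}(\Rno)$, we conclude that
\begin{equation}\label{eq-UV}
 U=H_\la V\quad\text{for some }\la>0,
\end{equation}
and $\la^{n-1}=M(u)/M(v)$ by \eqref{eq-M}. Taking $v=v_0$ and $u=S_\tau v_0$ in
\eqref{eq-UV} gives $S_\tau\Ga=\Ga$ for all $\tau>0$, which is
\eqref{eq-selfsim}. Then $\Ga\in\cS$ is its own tangent along every sequence, and
\eqref{eq-UV} with $v=\Ga$ shows that every tangent of $u$ is $\Ga_{M(u)}$.

\emph{Case $p=n$.} Let $U$ be a tangent of $u\in\cS$, and fix $\tau>0$. Apply
Lemma~\ref{lem-J} to $u$ and $S_\tau u+t$, and then Lemma~\ref{lem-sweep} with
$V_t=S_\tau U+t$, $t\in\R$. It follows that $S_\tau U-U$ is constant. This
constant is a locally bounded additive function of $\log\tau$, so
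$S_\tau U=U+a_U\log(1/\tau)$ for some $a_U\in\R$.

Let $U$ and $V$ be any two solutions with this scaling property. Testing with
$(U-V)(\eta_1-\eta_r)$, $r<1$, and using \eqref{eq-scale}, we obtain
\[
 \int(\eta_1-\eta_r)D(\nabla U,\nabla V)\,dx=(a_U-a_V)(M(U)-M(V))\log(1/r).
\]
The choice $U=\Ga$ and $V=0$ gives $a_\Ga>0$, and thus \eqref{eq-selfsim}.
The choice $V=\Ga_{M(u)}$ shows that each tangent of $u$ equals
$\Ga_{M(u)}-c$. The constant $c$ is determined, since tangents have mean value
zero on $Q_2\setminus Q_1$.
\end{proof}

\section{Fundamental solutions and Green functions}\label{sect-green}

Proposition~\ref{prop-tangent} leads to a comparison principle in which the
only information required at the pole is the flux.

\begin{lem}\label{lem-comp}
Let $u,v\in\cS$ be defined in $\Omo$, where $\Om$ is bounded, and assume that
$M(u)=M(v)$ and $Lv=0$ in $\Omo$. If $u\le v+K$ outside a compact subset of $\Om$,
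then $u\le v+K$ in $\Om$. If both $u$ and $v$ solve \eqref{eq-L} and have zero
boundary values, then $u=v$.
\end{lem}

\begin{proof}
Let $w=\theta_1(u-v-K)$, with $K=0$ in the second case. In both cases
$(1-\eta_r)w$ is an admissible test function. As $Lu\ge Lv$, we get from
\eqref{eq-scale} that
\[
 \int_{\{0<w<1\}}(1-\eta_r)D(\nabla u,\nabla v)\,dx
 \le\int|(A(\nabla S_ru)-A(\nabla S_rv))\cdot\nabla\eta_1|\,dx .
\]
The right-hand side tends to $0$ with $r$, by Proposition~\ref{prop-tangent}.
So the zero extension of $w$ has vanishing gradient in $\Rno$, and $w=0$. In the
second case we can also interchange $u$ and $v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Let $\Ga$ be as in Proposition~\ref{prop-tangent}. Near $0$, $\Ga_M$ belongs to
$\cS$ and has flux $M$, so $-L\Ga_M=M\delta_0$ by Proposition~\ref{prop-osc}.

In (a) we may assume that $u\ge0$ near $0$. If the singularity is not removable,
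then $u\in\cS$ by Lemma~\ref{lem-flux}\,(c), and $-Lu=M\delta_0$ with $M=M(u)$.
Lemma~\ref{lem-comp}, applied in a small box to $u$ and $\Ga_M$ in both orders,
shows that $u-\Ga_M$ is bounded there. Part (b) follows from
Propositions~\ref{prop-osc} and~\ref{prop-exist} and Lemma~\ref{lem-comp}. For
(c), apply Lemma~\ref{lem-comp} in large boxes, with $K>0$ arbitrarily small.
\end{proof}

\section{Equations with absorption}\label{sect-abs}

\emph{In this section $g(t)=t_+^s$, and $u\ge0$ is a solution of \eqref{eq-g}
in $\Omo$.}

\medskip

The three cases in Theorem~\ref{thm-abs} correspond to zero, finite positive
and infinite flux. Note that, by monotonicity,
\begin{equation}\label{eq-MM}
 \Ga_{M'}\ge(M'/M)^{1/(n-1)}\Ga_M\quad\text{if }M'>M .
\end{equation}

\begin{prop}\label{prop-weak}
If\/ $0<M=M(u)<\infty$, then $u/\Ga_M\to1$ as $x\to0$, and $s<q-1$.
\end{prop}

\begin{proof}
First let $p<n$. Lemma~\ref{lem-comp} gives $u\le\Ga_M+C$ near $0$. By
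Lemma~\ref{lem-flux}\,(d), for small $\eps>0$ and a.e.\ $y\in Q_2\setminus Q_1$,
the number $S_ru(y)+nKr^\ga$ is at least the mean value of $S_ru$ over
$\{x\in B(y,\eps):y\prec x\}$. This set has measure at least
$2^{-n}|B(y,\eps)|$. Since $S_ru\to\Ga_M$ in $L^1_{\rm loc}$ and $\Ga_M$ is
continuous, letting $r\to0$ and then $\eps\to0$ shows that
$S_ru\ge\Ga_M-o(1)$, uniformly in $Q_2\setminus Q_1$. Hence $u/\Ga_M\to1$. As
$u^s$ is integrable near $0$, so is $\rho^{-s\ga}$, which means that $s<q-1$.

If $p=n$, then Proposition~\ref{prop-tangent} gives $c_{r/2}-c_r\to a_M\log2$,
where $a_M=aM^{1/(n-1)}$. Thus $c_r/{\log(1/r)}\to a_M$. The claim follows, since
$u-c_r$ and $\Ga_M-a_M\log(1/r)$ are uniformly bounded in $Q_{2r}\setminus Q_r$.
\end{proof}

When $s>p_n-1$, all $\alpha_i$ in Theorem~\ref{thm-abs} are positive, and we let
\[
 d(x)=\max_i|x_i|^{1/\alpha_i}\quad\text{and}\quad T_ku(x)=k\,u(k^\alpha x).
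\]
The scaling $T_k$ preserves \eqref{eq-g}. We need the Keller--Osserman bound.
Let $N=p_1/(p_1-1)$ and $h_i(t)=C(1-|t/l|^N)^{-1/\alpha_i}$. If $C=C(l)$ is
large, then $(|h_i'|^{p_i-2}h_i')'\le h_i^s/n$ in $(-l,l)$. Hence
$\sum_ih_i(x_i)$ is a supersolution in the cube $(-l,l)^n$, and it blows up at
the boundary. By comparison with its translates, the nonnegative solutions in
any fixed open set are locally uniformly bounded. Together with
\eqref{eq-cacc}, this shows that for every compact $E\subset\Rno$ and all
small $k$,
\begin{equation}\label{eq-KO}
 \sup_ET_ku+\int_Ee(\nabla T_ku)\,dx\le C(E).
\end{equation}

\begin{lem}\label{lem-infty}
If $M(u)=\infty$, then $p_n-1<s<q-1$, and $u/\Ga_M\to\infty$ as $x\to0$, for
every $M>0$.
\end{lem}

\begin{proof}
Suppose that $s\ge q-1$. Then $\kappa:=\sum_i\alpha_i-s=(n-1)((s+1)\ga-1)\ge0$.
For a cutoff $\eta$ and $\psi_k(x)=\eta(k^{-\alpha}x)$, the integral
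\[
 \int A(\nabla u)\cdot\nabla\psi_k\,dx
 =k^\kappa\int A(\nabla T_ku)\cdot\nabla\eta\,dx
\]
stays bounded as $k\to0$, by \eqref{eq-KO}. Testing with $\eta-\psi_k$ then shows
that $u^s$ is integrable near $0$, a contradiction. So $s<q-1$.
Propositions~\ref{prop-exist}\,(b) and~\ref{prop-weak} now give
$\liminf_{x\to0}u/\Ga_M\ge1$ for all $M$, and $u/\Ga_M\to\infty$ by
\eqref{eq-MM}.

Suppose next that $s\le p_n-1$. Let $v$ be the solution with flux $1$ given by
Proposition~\ref{prop-exist} in a box $Q\Subset\Om$. For $k\ge1$, the function
\[
 z_k(x)=k\,v(k^{p_n/p_1-1}x_1,\dots,k^{p_n/p_{n-1}-1}x_{n-1},x_n)
\]
satisfies $Lz_k=k^{p_n-1-s}z_k^s\ge z_k^s$ in a punctured box contained in $Q$,
and tends to $0$ at the boundary of that box. Near $0$ we have $z_k\le kv\le u$.
Hence $z_k\le u$ by comparison. Since $v\ge1$ near $0$, there is a point
$(0,\dots,0,t)$, with $t>0$ independent of $k$, such that $u\ge k$ in a
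neighbourhood of it for each $k$. This contradicts the local boundedness of $u$.
\end{proof}

\begin{prop}\label{prop-strong}
Let $p_n-1<s<q-1$. Then \eqref{eq-g} has a positive continuous solution $W$ in
$\Rno$, with $M(W)=\infty$ and $T_kW=W$ for all $k>0$, such that $u/W\to1$ as
$x\to0$ whenever $M(u)=\infty$.
\end{prop}

The flux is now infinite, so Lemma~\ref{lem-J} is not available. Instead we
sweep with strict supersolutions.

\begin{proof}
Let $W_j$ be the solution with flux $j$ given by Proposition~\ref{prop-exist} in
$(-j,j)^n$. By Proposition~\ref{prop-weak}, \eqref{eq-MM} and comparison, $W_j$
increases with $j$. By the Keller--Osserman bound and Lemma~\ref{lem-cpt}, the
limit $W$ is a monotone solution in $\Rno$. Since $W\ge W_j$ for all $j$,
Proposition~\ref{prop-weak} forces $M(W)=\infty$. Also $M(T_kW)=\infty$, as
$(T_kW)^s$ is not integrable near $0$. So Lemma~\ref{lem-infty} and comparison
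give $T_kW\ge W_j$ for all $j$ and $k$, whence $T_kW=W$. As in
Section~\ref{sect-annuli}, $W$ is continuous. It is positive near $0$, and thus
comparable to $1/d$. Moreover, $\sum_i\alpha_ix_i\partial_iW=-W$ a.e., and each
term is nonpositive, so
\begin{equation}\label{eq-gradW}
 |x_i\partial_iW|\le W/\alpha_i\quad\text{a.e.}
\end{equation}

Now let $M(u)=\infty$, and choose a box $Q\Subset\Om$ and $K$ with $W\le K$ near
$\partial Q$. Lemma~\ref{lem-infty} and comparison give $W_j\le u+K$ in $Q$ for
large $j$. Hence $\liminf_{x\to0}u/W\ge1$.

For the upper bound, let $Z_\la(x)=W(\la^{-1/p_1}x_1,\dots,\la^{-1/p_n}x_n)$,
$\la\ge1$. Then $LZ_\la=Z_\la^s/\la$ and $T_kZ_\la=Z_\la$, and $Z_\la$ satisfies
\eqref{eq-gradW}. By monotonicity and self-similarity,
\begin{equation}\label{eq-Z}
 (\la'/\la)^{1/(s+1-p_1)}Z_\la\le Z_{\la'}\le(\la'/\la)^{1/(s+1-p_n)}Z_\la
 \quad\text{for }\la\le\la'.
\end{equation}
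Since $u\lesssim1/d$ near $0$ by \eqref{eq-KO}, the number
$\la_0=\inf\{\la\ge1:u\le Z_\la\text{ near }0\}$ is finite. By \eqref{eq-Z}, it
suffices to show that $\la_0=1$.

Suppose that $\la_0>1$, and let $\frac12(1+\la_0)\le\la<\la_0$. The constants
below are independent of $\la$ and of small $k$. Put $Z=Z_\la$,
$E=\{1\le d<2\}$, $E^*=\{\frac12\le d<4\}$ and
\[
 w_k=(T_ku-Z)_+,\quad D_k=D(\nabla T_ku,\nabla Z)\one_{\{w_k>0\}},\quad
 I(k)=\int_E(D_k+w_k)\,dx .
\]
For small $k$, $I(k)$ is bounded by \eqref{eq-KO}, and $w_k\lesssim\la_0-\la$ in
$E^*$ by \eqref{eq-Z}. In $E^*\cap\{w_k>0\}$ we have
$LT_ku-LZ\ge(1-1/\la)Z^s\gtrsim1$. Let $\psi\ge0$ be a Lipschitz function of $d$
with $\psi=1$ in $E$ and $\psi=0$ outside $E^*$. Testing with $\psi w_k$ yields
\begin{equation}\label{eq-Ik}
 I(k)\lesssim\sum_i\int_{E^*}w_k|A_i(\nabla T_ku)-A_i(\nabla Z)|\,
 |\partial_i\psi|\,dx .
\end{equation}
Where $\partial_i\psi\ne0$ we have $|x_i|=d^{\alpha_i}$, and so
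$|\partial_iZ|\lesssim1$ by \eqref{eq-gradW}. For $\zeta_i$ in a bounded set and
$\delta>0$,
\[
 |A_i(\xi)-A_i(\zeta)|\le\delta+C_\delta D(\xi,\zeta).
\]
Indeed, the left-hand side is at most $\delta$ if $|\xi_i-\zeta_i|$ is small,
and it never exceeds $D(\xi,\zeta)/|\xi_i-\zeta_i|$. Inserting this into
\eqref{eq-Ik} and rescaling the three dyadic parts of $E^*$ to $E$, we obtain
\[
 I(k)\le C\bigl(\delta+C_\delta(\la_0-\la)\bigr)\bigl(I(k/2)+I(k)+I(2k)\bigr).
\]
Choose first $\delta$ and then $\la$ so that the coefficient is at most
$\frac16$. Taking upper limits shows that $I(k)\to0$ as $k\to0$.

Thus $w_k\to0$ locally boundedly in $L^1_{\rm loc}(\Rno)$. Apply
Lemma~\ref{lem-sup}\,(b) to $T_ku-\sup_BZ$ in small balls $B$. As $Z$ is
continuous, we get $w_k\to0$ uniformly in $E$, that is,
$\limsup_{x\to0}u/Z_\la\le1$. By \eqref{eq-Z}, $u\le Z_{\la'}$ near $0$ for every
$\la'>\la$, which contradicts the definition of $\la_0$.
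\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-abs}]
If $M(u)=0$, then (a) holds by Lemma~\ref{lem-flux}\,(c). If $0<M(u)<\infty$,
then (b) holds and $s<q-1$, by Propositions~\ref{prop-osc}
and~\ref{prop-weak}. If $M(u)=\infty$, then $p_n-1<s<q-1$ and (c) holds, by
Lemma~\ref{lem-infty} and Proposition~\ref{prop-strong}. The three cases exclude
each other, since $\Ga\to\infty$ and $W/\Ga_M\to\infty$ as $x\to0$. Examples of
(b) and (c) in the stated ranges are provided by Propositions~\ref{prop-exist}
and~\ref{prop-strong}.
\end{proof}

\end{document}
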